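# Shrinking solitons attract every Kähler–Ricci flow: the Feldman–Ilmanen–Knopf conjecture in all dimensions, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a compact Kähler–Ricci flow contracts a fibre whose neighbourhood is biholomorphic to a neighbourhood of the core of a complete shrinking soliton with bounded Ricci curvature. We prove that the rescaled flow converges to that soliton, in a fixed holomorphic chart and at a polynomial rate. We assume no symmetry, curvature bound or initial closeness for the flow. It follows that smooth blow-downs and standard flipping contractions are Type I in every dimension, with unique singularity models.

## 1. Introduction

Let $\omega(t)$, $-T\le t<0$, solve $\partial_t\omega=-\mathrm{Ric}(\omega)$ on a compact Kähler manifold $X^n$ and become singular at $t=0$. Put $\tau=-t=e^{-s}$. The limiting class is $\pi^*[\omega_Y]$, where $\pi:X\to Y$ is a holomorphic map with connected fibres onto a normal compact Kähler space. This is the base-point-free theorem of Hacon–Xie (see [JS1, Theorem 2.1]); it may also be taken as a hypothesis.

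A *shrinker* is a complete Kähler manifold $(M,\omega_M)$ with $\mathrm{Ric}(\omega_M)+i\partial\bar\partial f=\omega_M$ and $\xi=\nabla^{1,0}f$ holomorphic. Let $\gamma_\zeta$, $\zeta\in\mathbb C$, be the flow of $\xi$. Let $\mathcal G$ be the group of biholomorphisms of $M$ that commute with it. The model flow is $\omega_M(t)=\tau\gamma_{s/2}^*\omega_M$. The *core* $E$ is the union of the bounded orbits of $\gamma_\zeta$. For the Feldman–Ilmanen–Knopf (FIK) shrinkers on $\mathcal O_{\mathbb P^{n-1}}(-k)$, the core is the zero section.

**Theorem A.** *Let $M$ be a shrinker with bounded Ricci curvature. Suppose that the germ of $X$ along $\pi^{-1}(y)$ is biholomorphic to the germ of $M$ along $E$, and identify the two. Then there are $\Psi\in\mathcal G$ and $c>0$ such that*
$$\lambda^{-2}(\Psi\circ\gamma_{\log\lambda})^*\omega(\lambda^2t)=\omega_M(t)+O(\lambda^{c})\qquad(\lambda\to0)$$
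*in every $C^k$ norm on compact subsets of $M\times(-\infty,0)$. In particular, $M$ is the unique tangent flow at every point of the fibre.*

**Theorem B.** *Suppose also that $M=N\times\mathbb C^d$, where $N$ is compact or has quadratic curvature decay. Then $|\mathrm{Rm}|\le C/\tau$ on a fixed neighbourhood of the fibre.*

**Corollary C.** *In each case below, every flow with limiting contraction $\pi$ is Type I. Its blow-ups along the nontrivial fibres converge to the stated model.*

1. *$\pi$ is the blow-up of a manifold along a submanifold of codimension $m\ge2$. The model is $\mathrm{FIK}^m\times\mathbb C^{n-m}$.*
2. *$\pi$ contracts disjoint divisors $\mathbb P^{n-1}$ with normal bundle $\mathcal O(-k)$, $0<k<n$. The model is the FIK shrinker on $\mathcal O(-k)$.*
3. *$\pi$ contracts disjoint copies of $\mathbb P^a$ with normal bundle $\mathcal O(-1)^{\oplus b}$, $b\le a$. The model is Chi Li's shrinker [Li] on this bundle.*
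4. *$\pi$ is a holomorphic fibre bundle whose fibre $N$ is a Fano manifold with a Kähler–Ricci soliton. The model is $N\times\mathbb C^{\dim Y}$.*

### Previous results

Feldman, Ilmanen and Knopf [FIK] conjectured that their soliton models the blow-down of a divisor. Song [So1] conjectured Type I behaviour for smooth divisorial contractions and flips.

- **With Calabi symmetry.** Máximo [Ma] proved convergence to FIK for an open set of $U(2)$-invariant metrics. The symmetric case was then treated by Song [So2], Guo–Song [GS] and Jian–Song–Tian [JST].
- **On surfaces.** Conlon–Hallgren–Ma [CHM], building on Cifarelli–Conlon–Deruelle, settled the noncollapsed case. The collapsed case is settled in [CCHZ, XZ2].
- **Birational contractions in higher dimensions.** Xu–Zhang [XZ1] study point blow-downs assuming a Type I bound. Chen–Hallgren–Lavoyer [CHL] assume that convergence to the shrinker is realized by holomorphic maps.
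- **Fano fibres.** The case where $Y$ is a point is due to Perelman, Tian–Zhu, Tian–Zhang–Zhang–Zhu and Dervan–Székelyhidi; see [TZZZ, DSz]. Jian–Song [JS2] proved the Type I bound in case 4 when the fibre is Kähler–Einstein.
- **General flows.** Jian–Song [JS1] proved that the *scalar* curvature is always Type I. The full curvature need not be [LTZ], so some hypothesis on the germ is necessary.

To my knowledge, Theorems A and B are new in this generality. So are cases 1–3 for $n\ge3$, and case 4 for non-Einstein fibres over a positive-dimensional base.

### Method

The main new step is a sharp local entropy inequality (§4): every tangent flow over $y$ has entropy at least that of $M$. We combine it with local stability (§3) and a construction of holomorphic charts (§5) in a continuity argument over initial metrics (§6).

Several ideas are borrowed. The continuity scheme comes from the compact case [TZZZ], and the compact entropy inequality is in [DSz]. Our determinant functional is a local, non-invariant version of that of Berman–Witt Nyström [BW]. The degeneration in Lemma 4.4 follows Berndtsson–Lempert [BL]. Section 3 is an improvement-of-flatness argument in the style of Savin and Chiu–Székelyhidi. Section 5 adapts the three-circles method of Donaldson–Sun [DS].

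## 2. Conventions and quoted results

Write $dV_\omega=\omega^n/((2\pi)^nn!)$, $\Delta=\mathrm{tr}_\omega i\partial\bar\partial$, $R=\mathrm{tr}_\omega\mathrm{Ric}$ and $\square=\partial_t-\Delta$.

A *weight* $\phi$ is a volume form $e^{-\phi}$, regarded as a metric on $-K$. If its curvature $\omega_\phi=i\partial\bar\partial\phi$ is positive, we write $dV_\phi=dV_{\omega_\phi}$. A section $S$ of $-(k-1)K$ defines a measure $|S|^2e^{-k\phi}$.

On $M$ we have $R\ge0$ and $R+\Delta f=n$, and $f$ is proper with quadratic growth. Normalize $f$ by $R+|\partial f|^2=f$, and put
$$\mu=\log\int_Me^{-f}dV,\qquad p(a)=e^{-a-\mu},\qquad e^{-\phi_M}=e^{n-f}dV .$$
Then $p(f)\,dV$ is a probability measure and $-\int p(f)\log p(f)\,dV=n+\mu$. The number $\mu$ is Perelman's entropy of $M$, so it does not depend on the choice of soliton potential.

We use the following results.

**(F1) Structure of $M$** (Sun–Zhang [SZ]). A shrinker is a polarized Fano fibration. Concretely, let $V_{l,\alpha}$ be the space of holomorphic sections of $-lK_M$ with $\gamma_\zeta^*S=e^{\alpha\zeta}S$. These *homogeneous* sections are algebraic, and $\bigoplus_{\alpha\le\Lambda}V_{l,\alpha}$ is finite dimensional for all $l\ge0$ and $\Lambda$. Nonconstant homogeneous functions have $\alpha>0$. Finitely many such functions $z_i$, together with homogeneous sections of some $-l_0K_M$, embed $M$ as a closed subvariety of an affine space times a projective space. The core $E=\{z=0\}$ is connected. The closure of $\gamma_{i\mathbb R}$ is a compact torus of isometries preserving $f$.

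We call the sets $\{|z|<c\}$ *standard domains*. They are weakly pseudoconvex and are preserved by $\gamma_\zeta$ for $\mathrm{Re}\,\zeta\le0$. A holomorphic section $S$ near $E$ is the sum of its homogeneous components, each of which extends to $M$. Let $\operatorname{ord}S$ be the least $\alpha$ that occurs, and let $\operatorname{in}S$ be that component.

Fix small standard domains $U_0\Subset U_1\Subset U$, regarded also as subsets of $X$. We may assume that $\pi^*\omega_Y=i\partial\bar\partial\psi$ near $\overline U$, where $\psi\ge0$ vanishes exactly on $E$.

**(F2) Estimates for the flow.** The parabolic Schwarz lemma gives $\omega(t)\ge c\,\pi^*\omega_Y$, with $c$ uniform on compact families of initial metrics. For each individual flow, $\tau|R|\le C$ [JS1, Theorem 1.1]. Hence the metrics $\omega(t)/\tau$ are noncollapsed and satisfy a uniform Sobolev inequality. The heat kernel satisfies [BZ, Ha]
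$$C^{-1}e^{-Cd_t^2(x,x')/(t'-t)}\le (t'-t)^nK(x',t';x,t)\le Ce^{-d_t^2(x,x')/(C(t'-t))},$$
and its mass outside $B_t(x',D)$ is at most $Ce^{-D^2/(C(t'-t))}$.

A *heat flow at $x$* is a limit $\nu_t$ of conjugate heat kernel measures based at points $(x_m,t_m)\to(x,0)$. Write $d\nu_t=H\,dV_{\omega(t)/\tau}$. Its variance is at most $C_n\tau$. Its Nash entropy $\mathcal N(\tau)=-\int\log H\,d\nu_t-n$ is nonincreasing in $\tau$ [Ba].

**(F3) Limit shrinkers.** Consider a sequence of blow-ups of compact flows, equipped with heat flows, whose Nash entropies tend to the same constant at every scale. By [Ba], a subsequence converges to the self-similar flow of a possibly singular *limit shrinker* $Z$.

The convergence is smooth on the regular part $Z_{\rm reg}$, which carries the whole limiting probability measure $c\,e^{-f_Z}dV$. Regions of bounded geometry and definite heat measure converge into $Z_{\rm reg}$. There are cutoffs $\chi\in C_c^\infty(Z_{\rm reg})$ with $\chi\to1$ and $\int|\nabla\chi|^2e^{-f_Z}dV\to0$.

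By Hallgren–Zhang [HZ], $Z$ is a simply connected polarized Fano fibration with klt singularities. Its smooth locus is $Z_{\rm reg}$, and $f_Z$ is proper. In particular, its core $E_Z$ is a compact connected analytic set on which every orbit accumulates. Regional fundamental groups of klt singularities are finite [Br], so $H^1(Z_{\rm reg};\mathbb R)=H^1(Z;\mathbb R)=0$. Also $H^1(M;\mathbb R)=0$, since $\pi_1(M)$ is finite.

Every smooth shrinker satisfies $R\le C_n$ (Li–Zhang [LZ, Theorem 1.1]).

**(F4) $L^2$ theory.**

(a) Suppose a manifold admits some complete Kähler metric, and $\omega_\phi>0$. Then a $\bar\partial$-closed $(0,1)$-form $\beta$ with values in $-(k-1)K$ equals $\bar\partial v$, where $\int|v|^2e^{-k\phi}\le k^{-1}\int|\beta|_{\omega_\phi}^2e^{-k\phi}$, provided the right side is finite (Hörmander–Demailly).

(b) If $\omega_\phi>0$, any orthonormal system of holomorphic sections satisfies $k^{-n}\sum|e_i|^2e^{-k\phi}\le(1+o(1))dV_\phi$ as $k\to\infty$. This is uniform on compact sets and over compact families of smooth weights. For a full orthonormal basis on $(M,\phi_M)$, the left side tends locally uniformly to $dV$ [MM].

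(c) Let $\Omega$ be a standard domain, let $x\in E$, and set
$$L_\Omega(\phi)=\log\sup_{0\ne g\in\mathcal O(\Omega)}\frac{|g(x)|^2}{\int_\Omega|g|^2e^{-\phi}} .$$
If $\phi_\zeta$ is continuous and jointly plurisubharmonic in $\zeta$ and the point, then $L_\Omega(\phi_\zeta)$ is subharmonic in $\zeta$ [Be, BP]. (Removing a hyperplane section reduces this to the Stein case.)

**(F5) Small perturbations** (Wang [Wa], after Savin). A solution of the parabolic complex Monge–Ampère equation that is sufficiently $C^0$-close to a fixed smooth solution has uniform interior derivative bounds. By Schauder theory, all interior derivatives of the difference are then bounded by constants times its $C^0$ norm.

## 3. Local stability

Put
$$\phi^M_t=\gamma_{s/2}^*\phi_M,\qquad r=\tau(1+f\circ\gamma_{s/2}),\qquad Q_\rho=\{r<\rho\}\subset M\times(-\infty,0).$$
The soliton identities and the Ricci bound give, with norms taken in $\omega_M(t)$,
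$$r\ge\tau,\quad -C\le\partial_tr\le-1,\quad|\partial r|^2\le r,\quad|i\partial\bar\partial r|\le C,\quad \partial_t(\tau\phi^M_t)=\log dV_{\omega_M(t)/\tau}.\tag{3.1}$$

A *potential* of a flow $\omega(t)$ on $Q_\rho$ is a function $u$ with
$$\omega(t)=\omega_M(t)+i\partial\bar\partial u,\qquad\partial_tu=\log\big(\omega(t)^n/\omega_M(t)^n\big).\tag{3.2}$$
We may subtract from $u$ any time-independent pluriharmonic function. By (3.1), for $\Psi\in\mathcal G$ the flow $\Psi^*\omega(t)$ has the potential
$$u^\Psi=\Psi^*u+\tau(\Psi^*\phi^M_t-\phi^M_t).$$

For $1\le\beta\le2$, the function $r^\beta$ has bounded time derivative and bounded complex Hessian on $Q_1$. So for each $C_1$ there is $C_2$ such that, for small $\delta$ and any $\eta$,
$$\pm\delta\big(C_1r^\beta+C_2(\eta-\tau)\big)\tag{3.3}$$
are a supersolution and a subsolution of (3.2) on $Q_1$.

Let $\mathcal L=\Delta-\mathrm{Re}\,\xi$. It is self-adjoint on $L^2(e^{-f}dV)$ and has discrete spectrum [CZ]. Let $\mathfrak b$ be the finite-dimensional space of real torus-invariant $L^2$ solutions of $\mathcal Lb=-b$.

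**Lemma 3.1.** *For $b\in\mathfrak b$, the field $\nabla^{1,0}b$ is holomorphic and commutes with $\xi$. Moreover $|b|\le C\|b\|(1+f)$ and $|\nabla b|\le C\|b\|(1+f)^{1/2}$.*

*There is $\beta\in(1,2)$ such that every solution of $\square v=0$ on $Q_1$, for the model flow, with $|v|\le1$ can be written*
$$v=h+\tau\, b\circ\gamma_{s/2}+v'.$$
*Here $h$ is time-independent and pluriharmonic, $|h|\le C$ on $Q_1$, $b\in\mathfrak b$, $\|b\|\le C$, and $|v'|\le Cr^\beta$ on $Q_{1/2}$.*

*Proof. Low eigenvalues.* The eigenspaces split under the torus. So consider a complex eigenfunction with $\mathcal Lb=-\lambda b$ and $(\xi-\bar\xi)b=mb$. After conjugating, we may assume $m\ge0$. Then $\bar\partial^*\bar\partial b=(\lambda-m/2)b$, and the weighted Bochner formula gives
$$(\lambda-m/2-1)\|\bar\partial b\|^2=\|\nabla^{0,1}\bar\partial b\|^2 .$$
Suppose $\lambda\le1$. Then either $b$ is holomorphic, or $\lambda=1$, $m=0$ and $\nabla^{1,0}b$ is holomorphic. In the second case this field commutes with $\xi$, because $b$ is torus invariant.

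*Growth.* We have $\mathcal Lf=n-f$ and $|\partial f|^2\le f$. So for large $C$ and $A$, the function
$$B_\lambda=(1+f)^\lambda-C(1+f)^{\lambda-1}$$
is positive and satisfies $(\mathcal L+\lambda)B_\lambda\le0$ on $\{f\ge A\}$. Integration by parts gives $\int fg^2e^{-f}\le C\int(|\nabla g|^2+g^2)e^{-f}$. Thus, for large $A$, the Dirichlet spectrum of $-\mathcal L$ on $\{f>A\}$ lies above $\lambda$, and the weak maximum principle holds there.

It follows that every nonnegative weighted $H^1$ subsolution of $\mathcal L+\lambda$ is $O((1+f)^\lambda)$. This applies to the absolute value of an eigenfunction. For $b\in\mathfrak b$, Bochner's formula shows that it also applies to $|\nabla b|$, with $\lambda=1/2$.

*Expansion.* Bernstein's estimate, with cutoffs that are functions of $r$, bounds $|\nabla v|$ on $Q_{3/4}$. Choose $\chi(r)$ equal to $1$ on $Q_{1/2}$ and supported in $Q_{3/4}$. Write $\chi v=\tilde v(\gamma_{s/2}\,\cdot\,,s)$. Then $\tilde v=0$ for $s\le0$, and $(\partial_s-\mathcal L)\tilde v$ is bounded and supported in $\{1+f\ge e^s/2\}$. Its weighted $L^2$ norm therefore decays faster than any exponential.

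Choose $\beta\in(1,2)$ below the first eigenvalue that exceeds $1$. Duhamel's formula gives
$$\tilde v=\sum_{\lambda\le1}e^{-\lambda s}b_\lambda+O_{L^2}(e^{-\beta s}),$$
with eigenfunctions $b_\lambda$ of bounded norm. By the first step, this sum corresponds to $h+\tau b\circ\gamma_{s/2}$.

Interior estimates give $|v'|\le C\tau^\beta$ where $f\circ\gamma_{s/2}\le A$. The growth bounds give $|v'|\le C$ on $Q_1$. On the rest of $Q_{1/2}$, compare $v'$ with a multiple of the heat supersolution $\tau^\beta B_\beta\circ\gamma_{s/2}$, which is comparable to $r^\beta$. ∎

**Proposition 3.2.** *There is $\delta_0>0$ such that any flow on $Q_\rho$ with a potential $|u|\le\delta_0\rho$ satisfies the conclusion of Theorem A.*

*Proof.* By scaling, take $\rho=1$. We claim that there are $\rho_0\in(0,1/2)$ and $\delta_0$ with the following property.

$(*)$ If $|u|\le\delta\le\delta_0$ on $Q_1$, then $\Psi^*\omega$ has a potential bounded by $\rho_0\delta/2$ on $Q_{\rho_0}$. Here $\Psi=\exp(-\delta\,\mathrm{Re}\nabla^{1,0}b)$ for some $b\in\mathfrak b$ with $\|b\|\le C$.

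It suffices to verify this along a subsequence of any sequence $(u_j,\delta_j)$ with $\delta_j\to0$. By (F5), $u_j/\delta_j$ subconverges locally smoothly to a heat solution $v$. Decompose $v$ by Lemma 3.1, and let $\Psi_j=\exp(-\delta_j\mathrm{Re}\nabla^{1,0}b)$. The gradient bound shows that $\Psi_j$ is globally defined and changes $r$ by a factor of at most $e^{C\delta_j}$.

The Lie derivative of $\phi_M$ along $\mathrm{Re}\nabla^{1,0}b$ is $-\mathcal Lb=b$. Hence $u_j'=(u_j-\delta_jh)^{\Psi_j}$ satisfies $|u_j'|\le C\delta_j$ on $Q_{3/4}$, and $u_j'/\delta_j\to v'$ locally uniformly.

Put $\eta=\rho_0^\beta$. For large $j$ we have $|u_j'|\le\delta_j(Cr^\beta+\eta)$ on $Q_{1/2}\cap\{\tau\ge\eta\}$. On $Q_{1/2}\cap\{\tau\le\eta\}$, use the barriers (3.3) shifted by $\pm\delta_j\eta$, with $C_1$ large enough to dominate on $\{r=1/2\}$. We obtain $|u_j'|\le C_3\delta_j\rho_0^\beta$ on $Q_{\rho_0}$, with $C_3$ independent of $\rho_0$ and of the sequence. Choosing $\rho_0$ with $C_3\rho_0^{\beta-1}\le1/2$ proves $(*)$.

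Iterating $(*)$ gives $\Psi^{(i)}\in\mathcal G$ such that $\Psi^{(i)*}\omega$ has a potential bounded by $2^{-i}\delta\rho_0^i$ on $Q_{\rho_0^i}$. The $i$-th correction is generated by an element of $\mathfrak b$ of norm $O(2^{-i}\delta)$. So the $\Psi^{(i)}$ and their inverses converge on compact sets at rate $2^{-i}$. Rescaling and applying (F5) finishes the proof. ∎

The next lemma converts closeness of metrics into closeness of potentials up to time $0$. Fix a standard domain $\Omega$ that contains the closure of the spatial projection of $Q_1$.

**Lemma 3.3.** *Let $\omega_j(t)$ be flows on $\Omega\times[-2,0)$ such that $\tau|R|\le C_0$ and $\omega_j-\tau\mathrm{Ric}(\omega_j)$ is exact. If $\omega_j(t)\to\omega_M(t)$ locally smoothly, then there are potentials $u_j$ with $\sup_{Q_1}|u_j|\to0$.*

*Proof.* The forms $\omega_j(-2)-\omega_M(-2)$ are exact. Since $-K$ is positive and $\Omega$ is weakly pseudoconvex, $H^1(\Omega,\mathcal O)=0$. By the open mapping theorem, these forms equal $i\partial\bar\partial u_j(-2)$ with $u_j(-2)\to0$ locally smoothly.

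Extend $u_j$ in time by (3.2). On $Q_1\cap\{\tau\ge\eta\}$, both $u_j$ and $\partial_tu_j$ tend to zero, and the same holds at $\tau=\eta$ over the whole spatial projection of $Q_1$. Also $|\partial_t^2u_j|=|R_j-R_M|\le C/\tau$. Integrating twice gives $|u_j|\le o(1)+C\eta$ for $\tau\le\eta$. Since $\eta$ is arbitrary, the lemma follows. ∎

## 4. The entropy inequality

**Theorem 4.1.** *Under the hypotheses of Theorem A, every heat flow at a point $x\in E$ satisfies $\mathcal N_0:=\lim_{\tau\to0}\mathcal N(\tau)\ge\mu$.*

We construct a functional that is bounded above along the flow and grows at rate at least $\mu-\mathcal N_0$.

### 4.1. Peak functions

**Lemma 4.2.** *Let $Z'$ be either $M$ or the regular part of a limit shrinker, with its soliton probability measure $\nu'$. Let $X_j$ be manifolds that admit complete Kähler metrics, and let $\phi_j$ be positively curved weights on them. Suppose that the complex structures and the forms $\omega_{\phi_j}$ converge smoothly to those of $Z'$ under embeddings of exhausting domains.*

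*Then there are $g_j\in\mathcal O(X_j)$ such that $|g_j|^2e^{-\phi_j}\to\nu'$ locally smoothly, with total masses tending to $1$. If $Z'=M$, every $S\in V_{l,\alpha}$ is a locally smooth limit of quotients $S_j/g_j^{l+1}$ with $S_j\in H^0(X_j,-lK)$.*

*Proof.* Write $e^{-\phi_j}=e^{-F_j}dV_{\phi_j}$ and $d\nu'=e^{-f'}dV$. Put $h_j=F_j-f'$ and $d^c_j=i(\bar\partial_j-\partial_j)$. The soliton equation gives $dd^c_jh_j\to0$. Since $H^1(Z';\mathbb R)=0$, on each compact set we can write $d_j^ch_j=2d\vartheta_j+o(1)$ with $\vartheta_j$ real. The functions $G_j=e^{h_j/2+i\vartheta_j}$ then satisfy
$$\bar\partial_j\log G_j\to0,\qquad |G_j|^2e^{-F_j}=e^{-f'}.$$

Apply (F4a) to $\bar\partial_j(\chi G_j)$, where $\chi$ is a cutoff of small weighted energy. A diagonal choice of $\chi$ gives $g_j$, and interior estimates give smooth convergence.

For the last statement, treat $\chi G_j^{l+1}S$ in the same way. The section $S$ is square integrable by (4.4) below, whose proof is independent of this lemma. ∎

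On $U$ we can write $\omega(t)-\tau\mathrm{Ric}(\omega(t))=i\partial\bar\partial w$, with $\partial_tw=n-\tau R$. Taking the trace gives $\square w=0$. By (F2), $|\partial_tw|\le C$, so $w$ extends continuously to $t=0$. Normalize it by $w(x,0)=0$, and set
$$F=w/\tau,\qquad e^{-\phi_s}=e^{-F}dV_{\omega(t)/\tau}.$$
Then
$$\omega_{\phi_s}=\omega(t)/\tau,\qquad\partial_s\phi_s=F,\qquad|F(x)|\le C .$$

If $g$ is holomorphic, then $q=|g|^2e^{-F}$ satisfies $\Delta\sqrt q\ge-C\sqrt q$ in the metric $\omega_{\phi_s}$. Moser iteration gives
$$q(x')\le C\int_{B(x',1)}q\,dV_{\phi_s}.\tag{4.1}$$
By the Schwarz lemma, $B(x,1)\subset U_0$ for large $s$. Therefore
$$L_{U_0}(\phi_s)\le C\quad\text{for large }s.\tag{4.2}$$

**Lemma 4.3.** *Let $\epsilon>0$. For all large $s$ there is $g\in\mathcal O(U)$ such that $q=|g|^2e^{-F}$ satisfies*
$$\int_Uq\,dV_{\phi_s}\le1+\epsilon,\qquad q\le\epsilon/2\ \text{ on }\overline U_1\setminus U_0,\qquad\log|g(x)|^2\ge-n-\mathcal N_0-\epsilon .$$

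*Proof.* It suffices to treat a subsequence of any sequence $s_j\to\infty$. Rescale the flow and $w$ so that the time in question is $-1$. By (F3) and Lemma 4.2, there are $g_j$ with $\|q_j-H_j\|_{L^1(U)}\to0$, where $H_j$ is the heat density. This gives the first assertion. The second follows from (4.1), the Gaussian bounds and the Schwarz lemma.

*A Lipschitz bound.* For $-2\le t\le-1$ put $q=|g_j|^2e^{-w}$. This is uniformly bounded on $U_1$, by (4.1) and $|\partial_tw|\le C$. Away from the zeros of $g_j$, the function $v=-\log q$ solves the heat equation. Set
$$a=q|\partial v|^2,\qquad b=q|v_{ij}-v_iv_j|^2+q|v_{i\bar j}|^2 .$$
Both extend smoothly across the zeros. Bochner's formula gives
$$\square q=-a,\qquad\square a\le-b+2|i\partial\bar\partial w|\,a,\qquad|\partial q|^2=qa,\qquad|\partial a|^2\le2ab .$$
For $\Lambda\ge4\sup q$, it follows that
$$\square\big((\Lambda+q)a\big)\le-a^2/4+C(1+|\mathrm{Ric}|^2).$$

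Now $\square R=|\mathrm{Ric}|^2$ and $|R|\le C_0$. So for large $\Lambda'$, the function $P=(\Lambda+q)a+\Lambda'(C_0-R)$ satisfies $\square P\le-cP^2+C$. Let $\chi$ be a cutoff pulled back from $Y$, supported in $U_1$ and equal to $1$ near $E$. Its gradient and Laplacian are bounded by the Schwarz lemma. The maximum principle applied to $(t+2)\chi^2P$ shows that $q_j$ is uniformly Lipschitz near $E$ at time $-1$.

*The value at $x$.* Let $d=d_{-1}(x,\cdot)$ and fix a large $D$. The Lipschitz bound, noncollapsing, $L^1$ convergence and the Gaussian lower bound give $q_j\ge C^{-1}e^{-Cd^2}$ on $\{d\le D\}$ for large $j$. Here $C$ is independent of $D$. So $v=w-\log|g_j|^2$ solves the heat equation on $\{d\le D\}\times[-1,0)$, and $|v|\le C(1+d^2)$ there.

Let $v_1$ and $v_2$ be the heat solutions on $X$ with data $v\,1_{\{d\le D\}}$ and $(1+d^2)1_{\{d\ge D/2\}}$ at time $-1$. On $\{d=D\}$, (F2) gives $|v-v_1|\le CD^2$ and $v_2\ge cD^2$. Hence $|v-v_1|\le Cv_2$ on $\{d\le D\}$. Evaluating at the points $(x_m,t_m)\to(x,0)$ that define $\nu$, we get
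$$-\log|g_j(x)|^2=-\int_{\{d\le D\}}\log q_j\,d\nu_{-1}+O(e^{-cD^2}).$$

On $\{d\le D\}$, both $q_j$ and $H_j$ are bounded above and below, and they are $L^1$-close. So we may replace $q_j$ by $H_j$ with error $o(1)$. Letting $j\to\infty$ and then $D\to\infty$ gives $-\log|g_j(x)|^2\to n+\mathcal N_0$. ∎

### 4.2. Homogeneous sections

Let $S\in V_{k-1,\alpha}$. Define its *level* to be $a=n+\alpha/k$, and put $m_S=|S|^2e^{-k\phi_M}$. The Lie derivative of $m_S$ along $\xi$ is $k(a-f)m_S$. So for compactly supported $\chi$,
$$\int\big(\chi'(f)|\partial f|^2+k(a-f)\chi(f)\big)\,m_S=0.\tag{4.3}$$
Taking decreasing cutoffs $\chi$ shows that $m_S$ has finite mass and that the mean of $f$ is at most $a$. Taking $(f-a)\chi(f)$ in place of $\chi(f)$ then gives
$$\int(f-a)^2m_S\le\frac ak\int m_S<\infty.\tag{4.4}$$

Fix $A>\sup R$ such that $\{f=A\}$ has measure zero. Let $S_i$ be a homogeneous orthonormal basis, on $M$, of the sum of the spaces of levels $a_i\le A$. We claim that, as $k\to\infty$,
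$$k^{-n}\sum m_{S_i}\to1_{\{f<A\}}dV\ \text{ in }L^1(M),\qquad k^{-n}\sum\Big|\chi(a_i)-\int\chi(f)\,m_{S_i}\Big|\to0\tag{4.5}$$
for every Lipschitz function $\chi$.

Different levels are orthogonal on torus-invariant sets. So by (4.4), a unit section with levels $>A$ has mass $O(1/k)$ on $\{f\le A-\eta\}$. Likewise, a unit section with levels $\le A$ has mass $O(1/k)$ on $\{f\ge A+\eta\}$. By the local bound in (F4b), the two partial Bergman densities are therefore $o(k^n)$ on compact subsets of $\{f<A\}$ and $\{f>A\}$ respectively. Also, there are $O(k^n)$ sections $S_i$, since each has most of its mass in $\{f\le A+1\}$. Now (F4b) and (4.4) give (4.5).

Write $|S|_M^2=|S|^2e^{-(k-1)\phi_M}$. We have $\xi\log|S_i|_M^2=ka_i-n-(k-1)f$, which is negative on $\{f\ge A+1\}$ for large $k$. That set contains no critical point of $f$, so every backward gradient trajectory leaves it. Hence
$$\sup_M\sum|S_i|_M^2\le Ck^n.\tag{4.6}$$

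### 4.3. The functional

Filter the $L^2$ holomorphic sections of $-(k-1)K$ on $U_1$ by their least level. The graded piece of level $a$ is the space of homogeneous sections of that level. A smooth weight $\phi$ on $\overline U_1$ induces a quotient Hermitian form on this piece. Let $D_a(\phi)$ be its determinant, and define
$$\mathcal E_k(\phi)=-k^{-n-1}\sum_{a\le A}p(a)\log\frac{D_a(\phi)}{D_a(\phi_M)} .$$
Put $c_k=k^{-n}\sum p(a_i)$. By (4.5), $c_k\to c_A:=\int_{\{f<A\}}p(f)\,dV$.

We need two properties. First,
$$\frac{d}{d\delta}\Big|_{\delta=0}\mathcal E_k(\phi+\delta u)=k^{-n}\sum p(a_i)\int u\,|e_i|^2e^{-k\phi},\tag{4.7}$$
where the $e_i$ are the minimal-norm lifts of orthonormal bases of the graded pieces. These lifts form an orthonormal system.

Second, if $g$ is holomorphic near $\overline U_1$, $g(x)\neq0$ and $k\delta\in\mathbb N$, then
$$\phi'\ge\phi+\delta\log|g|^2\quad\Longrightarrow\quad\mathcal E_k(\phi')\ge\mathcal E_k(\phi)+c_k\delta\log|g(x)|^2.\tag{4.8}$$
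Indeed, multiplication by $g^{k\delta}$ is a contraction from the $\phi$-norm to the $\phi'$-norm. It preserves the filtration, and it acts on each graded piece by the scalar $g(x)^{k\delta}$.

**Lemma 4.4.** *Let $\omega_\phi>0$ and $B=\sup_{U_1}|\phi-\phi_M|$. Then*
$$\limsup_{k\to\infty}\mathcal E_k(\phi)\le L_{U_0}(\phi)+n+\mu+B(1-c_A).$$

*Proof.* Choose the $S_i$ to diagonalize the quotient forms of $\phi$. Their minimal lifts $\tilde S_i$ are mutually orthogonal. Write $e^{-k\lambda_i'}$ for their squared norms, and put $\lambda_i=\min(\lambda_i',B)$.

The quotient forms of $\phi$ and $\phi_M$ differ by a factor of at most $e^{kB}$. The quotient form of $\phi_M$ is at most the $L^2(M)$ form. The min–max principle therefore gives
$$|\lambda_i|\le B,\qquad\mathcal E_k(\phi)\le k^{-n}\sum p(a_i)\lambda_i.$$

*Step 1: an invariant path.* For $0\le\varsigma\le1$, define on $M$
$$u_\varsigma=\max\Big\{-B\varsigma,\ \frac1k\log\sum e^{k\varsigma\lambda_i}|S_i|_M^2\Big\},\qquad\ell(\varsigma)=-\log\int_Me^{-u_\varsigma}p(f)\,dV .$$
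The weights $\phi_M+u_{\mathrm{Re}\,\varsigma}$ are jointly plurisubharmonic and torus invariant. For an invariant weight $\phi'$, averaging $g$ over the torus gives $L_\Omega(\phi')=-\log\int_\Omega e^{-\phi'}$. Applying (F4c) on an exhaustion of $M$ shows that $\ell$ is convex. By (4.6), $\ell(0)\to0$.

Put $v=\sum\lambda_i|S_i|_M^2/\sum|S_i|_M^2$ on the set where $f<A$ and $\sum|S_i|_M^2\ge1$. Put $v=-B$ elsewhere. Jensen's inequality gives $u_\varsigma\ge\varsigma v$. Since $|v|\le B$, it follows that
$$\ell(\varsigma)\ge\varsigma\int v\,p(f)\,dV-\varsigma^2B^2 .$$
By (4.5),
$$\int v\,p(f)\,dV=k^{-n}\sum p(a_i)\lambda_i-B(1-c_A)+o(1).$$
Convexity gives $\ell(1)\ge\ell(0)+(\ell(\varsigma)-\ell(0))/\varsigma$. Letting $k\to\infty$ and then $\varsigma\to0$, we obtain
$$\mathcal E_k(\phi)-B(1-c_A)-o(1)\le\ell(1)\le n+\mu+L_{U_0}(\phi_M+u_1).$$

*Step 2: degeneration to initial terms.* For $\mathrm{Re}\,\zeta\le0$, put $S_i^\zeta=e^{-\alpha_i\zeta}\gamma_\zeta^*\tilde S_i$, where $\alpha_i=k(a_i-n)$. Define
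$$\phi_\zeta=\phi_M+\max\Big\{-B,\ \frac1k\log\sum e^{k\lambda_i}|S_i^\zeta|_M^2\Big\}.$$
This family is jointly plurisubharmonic. Holomorphic functions are constant on $E$, so $L_{U_0}(\phi_\zeta)$ depends only on $\mathrm{Re}\,\zeta$. It is therefore convex.

As $\mathrm{Re}\,\zeta\to-\infty$, we have $S_i^\zeta\to S_i$ uniformly on $U_0$. So this convex function has the finite limit $L_{U_0}(\phi_M+u_1)$ at $-\infty$, and hence is nondecreasing.

Finally, (F4b) applied to the orthonormal system $e^{k\lambda_i'/2}\tilde S_i$ gives $\phi_{\zeta=0}\le\phi+o(1)$ on $U_0$. Thus $L_{U_0}(\phi_M+u_1)\le L_{U_0}(\phi)+o(1)$. Together with Step 1, this proves the lemma. ∎

### 4.4. Proof of Theorem 4.1

Fix $\epsilon>0$, and choose $s_1$ so that Lemma 4.3 applies for $s\ge s_1$. Fix such an $s$, with its $g$ and $q$. Choose a smooth function $G$ on $\overline U_1$ with $\max(q,\epsilon)\le G\le q+\epsilon$ and $G=\epsilon$ outside $U_0$. Then $F\ge\log|g|^2-\log G$.

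If $s'<s'+\delta$ are both close enough to $s$, then
$$\phi_{s'+\delta}\ge\phi_{s'}+\delta(\log|g|^2-\log G-\epsilon).$$
Moreover, for $0\le\delta'\le\delta$, the weights $\phi_{s'}-\delta'\log G$ are positively curved and have volume forms at most $(1+\epsilon)dV_{\phi_s}$.

Let $\phi$ be one of these weights, and take $e_i$ as in (4.7). Put $p_i=p(a_i)$ and $y_i=\int(G-\epsilon)|e_i|^2e^{-k\phi}\ge0$. Jensen's inequality and concavity of the logarithm give
$$-p_i\int\log G\,|e_i|^2e^{-k\phi}\ \ge\ -p_i\log(\epsilon+y_i)\ \ge\ -p_i\log(\epsilon+p_i)+\frac{p_i^2}{\epsilon+p_i}-y_i .$$
By (F4b), $k^{-n}\sum y_i\le(1+\epsilon)^2+o(1)$.

Take $\delta$ rational, and let $k\to\infty$ with $k\delta\in\mathbb N$. From (4.5), (4.7) and (4.8),
$$\liminf_k\big(\mathcal E_k(\phi_{s'+\delta})-\mathcal E_k(\phi_{s'})\big)\ge\delta\,J(\epsilon,A),$$
where, writing $p=p(f)$,
$$J(\epsilon,A)=\int_{\{f<A\}}\Big(-p\log(\epsilon+p)+\frac{p^2}{\epsilon+p}\Big)dV-(1+\epsilon)^2-c_A(n+\mathcal N_0+2\epsilon).$$

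Let $s_2-s_1$ be positive and rational. By compactness, we can partition $[s_1,s_2]$ into finitely many intervals of the above kind. Sum the inequalities, and apply Lemma 4.4 and (4.2). This gives
$$(s_2-s_1)J(\epsilon,A)\le C+B(s_1)+B(s_2)(1-c_A),$$
where $B(s)=\sup_{U_1}|\phi_s-\phi_M|$.

Let $A\to\infty$ and then $s_2\to\infty$. We get $J(\epsilon,\infty)\le0$. As $\epsilon\to0$, dominated convergence gives
$$J(\epsilon,\infty)\to(n+\mu+1)-1-(n+\mathcal N_0)=\mu-\mathcal N_0 .$$
Hence $\mathcal N_0\ge\mu$. ∎

## 5. Recovering holomorphic charts

Smooth closeness to $M$ does not by itself provide a holomorphic chart. This section constructs one. Fix $x\in E$. All flows considered are flows on $X$ with limiting class $\pi^*[\omega_Y]$.

### Algebraic data

By (F1), we may embed $M$ using bases $\mathbf S$ of finitely many full spaces $V_{l,\alpha}$, where $l\in\{0,l_0\}$ and $\alpha>0$ if $l=0$. Polynomials in these variables are bigraded by $(l,\alpha)$. Choose $d$ so that $M$ is cut out by the space $I$ spanned by its bihomogeneous relations of degree at most $d$.

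Let $\Gamma=\prod GL(V_{l,\alpha})$. For $g\in\Gamma$, let $I_g$ be the corresponding space of relations of $g\mathbf S$. The spaces $I_g$ form an orbit of an algebraic group in a Grassmannian. Such an orbit is locally closed, and the orbit map is open onto it. Therefore
$$I_{g_m}\to I\quad\Longrightarrow\quad I_{g_m}=I_{h_m}\text{ for some }h_m\to1.\tag{5.1}$$
If $I_g=I$, then $g$ restricts to an element of $\mathcal G$.

Choose $\kappa>0$ so small that, for each bidegree $(l,\alpha)$ of a monomial of degree at most $d$, the only homogeneity of $-lK$ in $[\alpha-\kappa,\alpha+(d+1)\kappa]$ is $\alpha$. Call the finitely many numbers $\alpha\pm\kappa$ and $\alpha+(d+1)\kappa$ the *test exponents* for $-lK$.

### A three-ball inequality

Fix $D>2\operatorname{diam}E+2$ and a small $\theta>0$. Let $B_i$ be the ball of radius $D$ about $x$ in the metric $\theta^{-2i}\omega(-\theta^{2i})$. Let $\|S\|_i$ be the supremum of $|S|$ over $B_i$, measured in that metric.

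Consider first the model flow, with any base point in $E$, and let $\beta$ be a test exponent. Split a holomorphic section $S$ into its parts of homogeneity less than and greater than $\beta$. These projections are bounded, since they are orthogonal on a standard domain and one of them has finite rank. Homogeneity then gives, for some $c>0$,
$$\|S\|_1\le C\theta^{c}\big(\theta^\beta\|S\|_0+\theta^{-\beta}\|S\|_2\big).$$

Fix $\theta$ so small that three conditions hold on the model:

- $C\theta^c\le1/4$;
- $B_1$ is relatively compact in the concentric ball of half the radius of $B_0$;
- $\|S\|_1\ge2\theta^{\alpha+\kappa}\|S\|_0$ on $\bigoplus_{\alpha'\le\alpha}V_{l,\alpha'}$, for each space $V_{l,\alpha}$ used in the embedding.

Call a flow *$\epsilon$-close at $i$* if there is a smooth embedding $\Phi:\{f<1/\epsilon\}\to U$ with two properties. First, $\Phi^{-1}(x)$ lies within distance $\epsilon$ of $E$. Second, the pulled-back complex structure and the forms $\theta^{-2i}\Phi^*\omega(\theta^{2i}t)$ are $\epsilon$-close in $C^{\lfloor1/\epsilon\rfloor}$ to those of the model, for $-1/\epsilon\le t\le-\epsilon$.

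Suppose $\epsilon$ is small and the flow is $\epsilon$-close at all $i\ge i_0$. Then the balls $B_i$ are nested. By Montel's theorem, the three-ball inequality persists with constant $1/2$. That is, for $S$ holomorphic on $B_{i_0}$,
$$i\longmapsto\theta^{-i\beta}\|S\|_i\quad\text{is convex for }i\ge i_0.\tag{5.2}$$

Call such a flow *$\epsilon$-regular from $i_0$* if, in addition, $E\subset B_i$ for all $i\ge i_0$, and $\|S\|_i=O(\theta^{i\beta})$ for every test exponent $\beta$ and every germ $S$ along $E$ with $\operatorname{ord}S>\beta$. A bounded convex sequence is nonincreasing. So for a regular flow and $S$ holomorphic on $B_i$, $i\ge i_0$,
$$\operatorname{ord}S>\beta\quad\Longrightarrow\quad\|S\|_{i+1}\le\theta^\beta\|S\|_i .\tag{5.3}$$

**Lemma 5.1.** *For each $\eta>0$ there are $\epsilon$ and $N$ with the following property. Suppose a flow is $\epsilon$-regular from $i_0$. Then there are spaces $W_{l,\alpha}$ of holomorphic sections on $B_{i_0}$ that $\operatorname{in}$ maps isomorphically onto the embedding spaces $V_{l,\alpha}$, with*
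$$\theta^{\alpha+\kappa}\|S\|_i\le\|S\|_{i+1}\le\theta^{\alpha-\kappa}\|S\|_i\qquad(S\in W_{l,\alpha},\ i\ge i_0).\tag{5.4}$$
*For each $i\ge i_0+N$, with chart $\Phi$, these spaces have bases $\hat{\mathbf S}$ such that:*

1. *$\Phi(\{f\le1/\eta\})\subset B_{i-N}$, and $\Phi^*\hat{\mathbf S}$ is $\eta$-close to $\mathbf S$ in $C^{\lfloor1/\eta\rfloor}$ on $\{f\le1/\eta\}$;*
2. *$\operatorname{in}\hat{\mathbf S}=g\mathbf S$ with $I_g=I$;*
3. *$\|P(\hat{\mathbf S})\|_i\le C_P\theta^{\kappa(i-i_0)}$ for every bihomogeneous $P\in I$.*

*Proof.* For small $\epsilon$, Lemma 4.2 and compactness give an injective linear map from $\bigoplus_{\alpha'\le\alpha}V_{l,\alpha'}$ to holomorphic sections on $B_{i_0}$ that approximates the identity in the chart. Every nonzero $S$ in its image satisfies $\|S\|_{i_0+1}>\theta^{\alpha+\kappa}\|S\|_{i_0}$.

Let $W_{l,\alpha}$ be the subspace of the image on which $\operatorname{ord}\ge\alpha$. Counting conditions gives $\dim W_{l,\alpha}\ge\dim V_{l,\alpha}$. By (5.3), no nonzero element has order greater than $\alpha$. So $\operatorname{in}$ is an isomorphism, and (5.4) follows from (5.2) and (5.3).

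Next, let $\hat{\mathbf S}$ be any bases with bounded $\|\cdot\|_i$-norms. Let $P$ be a relation of $\operatorname{in}\hat{\mathbf S}$ of bidegree $(l,\alpha)$ and degree at most $d$, with bounded coefficients. By (5.4), $\|P(\hat{\mathbf S})\|_{i_0}\le C\theta^{-(i-i_0)(\alpha+d\kappa)}$. Also $\operatorname{ord}P(\hat{\mathbf S})>\alpha+(d+1)\kappa$, since its component of homogeneity $\alpha$ vanishes. So (5.3) gives
$$\|P(\hat{\mathbf S})\|_i\le C\theta^{\kappa(i-i_0)}.\tag{5.5}$$

Finally, consider any sequence of flows and indices with $\epsilon\to0$ and $i-i_0\to\infty$. By (5.4), sections in $W_{l,\alpha}$ with $\|S\|_i=1$ subconverge in the charts to holomorphic sections on all of $M$. The limits satisfy (5.4) at every integer index, so they belong to $V_{l,\alpha}$. Norms are preserved in the limit and the dimensions agree. We can therefore choose bases with $\hat{\mathbf S}\to\mathbf S$.

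Write $\operatorname{in}\hat{\mathbf S}=g\mathbf S$. By (5.5), every limit of the spaces $I_g$ is contained in $I$, and so $I_g\to I$. Take $h\to1$ from (5.1), and replace $\hat{\mathbf S}$ by $h^{-1}\hat{\mathbf S}$. Then 1–3 hold along a subsequence. This proves the lemma by contradiction. ∎

**Lemma 5.2.** *Let $Z_m$ be limit shrinkers. Let $\iota_m$ be holomorphic embeddings of exhausting domains of $M$ into their regular parts. Suppose that $\iota_m^*\omega_{Z_m}(t)\to\omega_M(t)$ locally smoothly and that $\iota_m(E)$ meets $E_{Z_m}$. Then for large $m$, the flow of $Z_m$ is holomorphically isometric to that of $M$, by a map taking $E_{Z_m}$ to $E$.*

*Proof.* The regular parts are quasi-projective, so they admit complete Kähler metrics. Lemma 4.2 expresses the functions $z_i$ as limits of quotients of holomorphic functions on them. By normality, the numerators and denominators extend to $Z_m$. They are therefore constant on $E_{Z_m}$. Evaluating at a point of $\iota_m(E)\cap E_{Z_m}$ shows that the constant values of the quotients tend to zero.

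Hence, for large $m$, the connected set $E_{Z_m}$ misses $\iota_m(\partial U)$ and so lies in $\iota_m(U)$. The singular set of $Z_m$ is closed and invariant, and every orbit accumulates on the core. Therefore $Z_m$ is smooth, and $R_{Z_m}\le C_n$ by (F3).

Lemma 3.3 and Proposition 3.2 now apply to $\iota_m^*\omega_{Z_m}(t)$. So its blow-ups at a point of $\iota_m(E)\cap E_{Z_m}$ subconverge to the flow of $M$, based in $E$. By self-similarity, they also subconverge to the flow of $Z_m$, based in $E_{Z_m}$. The two pointed flows are thus isomorphic. Each core is the common level set of all holomorphic functions through the base point, so the cores correspond. ∎

## 6. Proofs of the main results

Call a flow on $X$ *captured* if there are $\Psi\in\mathcal G$ and $\rho>0$ such that $\Psi^*(\omega|_U)$ is defined on $Q_\rho$ and has a potential with $\sup|u|<\delta_0\rho$. By Proposition 3.2, it suffices for Theorem A to show that the given flow is captured.

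Choose a weight $\phi_X$ on $X$ such that $\hat\omega_t=\pi^*\omega_Y+\tau\omega_{\phi_X}$ equals $\omega(-T)$ at $\tau=T$. Every flow in these classes can be written as $\hat\omega_t+i\partial\bar\partial\varphi$, where
$$\partial_t\varphi=\log\big(dV_{(\hat\omega_t+i\partial\bar\partial\varphi)/\tau}\,/\,e^{-\phi_X}\big).\tag{6.1}$$
It exists until time $0$ by the Tian–Zhang existence theorem.

### Step 1. Some flow is captured

If $M$ is compact, then $X=M$ and we use the soliton itself. Otherwise put $4c=\min_{\partial U}\psi>0$.

On $U$, the model flow solves (6.1) with $\varphi^M=\tau(\phi^M_t-\phi_X)-\psi$. Since $\partial_s\phi^M_t=f\circ\gamma_{s/2}-n$, the function $\varphi^M$ converges uniformly to $r_0-\psi$ as $t\to0$, where $r_0=\lim_{t\to0}r$. We have $r_0\circ\gamma_\zeta=e^{2\zeta}r_0$ for real $\zeta$. After replacing $\omega_M$ by its pullback under a dilation, we may assume $r_0\le c$ on $\overline U$.

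For small $\epsilon$, take a fixed regularized maximum of $\varphi^M(-\epsilon)$ and $-2c$, and extend it by $-2c$ outside $U$. This is a Kähler potential for $\hat\omega_{-\epsilon}$, and it equals $\varphi^M(-\epsilon)$ on $U'=U\cap\{\psi<c\}$. As $\epsilon\to0$, it converges uniformly to a continuous $\pi^*\omega_Y$-plurisubharmonic function $\varphi_*$. Let $\varphi^\epsilon$ be the solution of (6.1) on $[-\epsilon,0)$ with this initial value.

We claim that $\sup|\varphi^\epsilon-\varphi_*|\to0$. At a spatial minimum of $\varphi^\epsilon-(1-\epsilon/T)\varphi_*$, the evolving metric is at least $(\tau/T)\omega(-T)$. So $\partial_t\varphi^\epsilon\ge-C$ there. For any smooth approximation $\varphi'$ of $\varphi_*$, at a spatial maximum of $\varphi^\epsilon-\varphi'$ we have $\partial_t\varphi^\epsilon\le C(\varphi')-n\log\tau$. Integrating these two bounds proves the claim.

Thus $u=\varphi^\epsilon-\varphi^M$ is a potential on $U'\times[-\epsilon,0)$. It vanishes initially and satisfies $|u|\le\delta(\epsilon)\to0$. Fix $\rho_1<1$ such that $\{r\le\rho_1\}$ lies over $U'$. The barriers (3.3) with $\beta=1$ give
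$$|u|\le\delta(\epsilon)\big(r/\rho_1+C(\epsilon-\tau)\big).$$
So $|u|\le C\delta(\epsilon)\epsilon$ on $Q_\epsilon$, and this flow is captured when $\epsilon$ is small.

Fix one such flow. At its initial time, join its metric linearly to that of the given flow. Let $\omega^\sigma(t)$, $0\le\sigma\le1$, be the resulting flows, and let $\mathcal C$ be the set of $\sigma$ for which $\omega^\sigma$ is captured. Then $0\in\mathcal C$, and we must show that $1\in\mathcal C$.

### Step 2. $\mathcal C$ is open

The maximum principle for (6.1) gives $\sup|\varphi^\sigma-\varphi^{\sigma'}|\le C|\sigma-\sigma'|$. Adding $\Psi^*(\varphi^{\sigma'}-\varphi^\sigma)$ to a potential for $\Psi^*\omega^\sigma$ gives a potential for $\Psi^*\omega^{\sigma'}$. So capture is an open condition.

### Step 3. Entropy pinching

Let $\sigma_j\in\mathcal C$ converge to $\sigma_\infty$. Let $\nu^j$ be a heat flow for $\omega^{\sigma_j}$ obtained from kernels based at points $(x,t_m)$. The tangent flow of a captured flow is $M$, so $\mathcal N^j(\tau)\le\mu$ for all $\tau$.

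A subsequence of the $\nu^j$ converges smoothly, at negative times, to a conjugate heat flow $\nu^\infty$ for $\omega^{\sigma_\infty}$ with variance at most $C_n\tau$. We check that $\nu^\infty$ is a heat flow at a point of $E$.

Let $\tilde\psi\ge0$ be the pullback of a smooth function on $Y$ that vanishes only at $y$. The Schwarz lemma bounds $|\Delta\tilde\psi|$ uniformly in $\sigma$. Hence $\int\tilde\psi\,d\nu^j_t\le C\tau$, and the same holds for $\nu^\infty$. Together with the variance bound, this gives points $(x_m,t_m)\to(x',0)$ with $x'\in E$ and $\int d_{t_m}(x_m,\cdot)\,d\nu^\infty_{t_m}\to0$. By monotonicity of the $W_1$-distance [Ba], the kernels based at $(x_m,t_m)$ converge to $\nu^\infty$.

Theorem 4.1 now gives $\lim_{\tau\to0}\mathcal N^\infty(\tau)\ge\mu$. For fixed $\tau$ we have $\mathcal N^j(\tau)\to\mathcal N^\infty(\tau)$. By monotonicity,
$$\mathcal N^j(\tau_j)\to\mu\qquad\text{for every sequence }\tau_j\to0.\tag{6.2}$$

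### Step 4. Closeness begins at a uniform scale

Choose $\eta$ small enough for the applications of Lemmas 5.2 and 3.3 below. In Lemma 3.3, use the scalar curvature bound of the single flow $\omega^{\sigma_\infty}$. Then choose $\epsilon\ll\eta$ so that Lemma 5.1 holds with $2\epsilon$.

By Proposition 3.2, each $\omega^{\sigma_j}$ is $\epsilon$-close at all large $i$. Let $i_j$ be the least index from which this holds. The same proposition gives $E\subset B_i$ for large $i$, and $\|S\|_i=O(\theta^{i\operatorname{ord}S})$, because $\mathcal G$ preserves orders. So $\omega^{\sigma_j}$ is $\epsilon$-regular from $i_j$.

We claim that $i_j$ is bounded. Suppose instead that $i_j\to\infty$. By (6.2), the flows rescaled at index $i_j$ subconverge to a limit shrinker $Z$. Since $Z$ is self-similar, we can choose $N_j\to\infty$ so slowly that the flows rescaled at index $i_j+N_j$ also converge to $Z$.

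Closeness gives $\tau|R(x,t)|\le C$ for $\tau\le\theta^{2i_j}$, uniformly in $j$. Perelman's reduced-length bound, applied to the constant path, shows that the heat density satisfies $H^j(x,t)\ge c$ at these times. By the local Harnack inequality, the charts carry definite heat measure. So for both rescalings, the charts subconverge into $Z_{\rm reg}$. The limit of $x$ has $f_Z$ bounded along its forward orbit, and therefore lies in $E_Z$.

Apply Lemma 5.1 at index $i_j+N_j$. The bases $\hat{\mathbf S}$ subconverge to holomorphic sections on a region of $Z_{\rm reg}$. By item 3 and analytic continuation, the limits satisfy all the relations in $I$. They therefore define a holomorphic map into $M$. By item 1, this map is close to the inverse of the limiting chart.

Inverting it on a smaller region gives a holomorphic embedding $\iota$ of a large domain of $M$, with $\iota^*\omega_Z(t)$ close to $\omega_M(t)$. The size of the domain and the accuracy are controlled by $\eta$. The functions in $\hat{\mathbf S}$ have positive order, so they vanish at $x$. Hence $\iota(E)$ meets $E_Z$.

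For small $\eta$, Lemma 5.2 gives $(Z,E_Z)\cong(M,E)$. So the flows rescaled at index $i_j$ converge smoothly to the model, with $x$ converging into $E$. By the Schwarz lemma, the charts of this convergence eventually lie in $U$. Thus $\omega^{\sigma_j}$ is $\epsilon$-close at $i_j-1$ for large $j$. This contradicts the choice of $i_j$.

### Step 5. $\mathcal C$ is closed

By Step 4, all the flows $\omega^{\sigma_j}$ are $\epsilon$-regular from a common index $i_0$. So $\omega^{\sigma_\infty}$ is $2\epsilon$-close at every $i\ge i_0$, and $E\subset B_i$ for this flow too.

By the uniform Schwarz lemma, any given germ along $E$ is defined on $B_{i_1}$ for an index $i_1$ independent of $j$. Hence (5.3) passes to the limit, and $\omega^{\sigma_\infty}$ is $2\epsilon$-regular.

Apply Lemma 5.1 to this flow. For $S\in W_{l,\alpha}$, the germ $S-\operatorname{in}S$ has order greater than $\alpha+(d+1)\kappa$. By (5.3) and (5.4), for large $i$,
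$$\|S-\operatorname{in}S\|_{i-N}\le C\theta^{\kappa i}\|S\|_i .$$
So for large $i$ we may replace $\hat{\mathbf S}$ by $\operatorname{in}\hat{\mathbf S}=g\mathbf S$ in item 1, with an arbitrarily small additional error on a slightly smaller set.

By item 2, $g$ defines an element of $\mathcal G$, and we have just shown that $g\circ\Phi$ is close to the identity. Put $\Psi=g^{-1}$. Then $\theta^{-2i}\Psi^*\omega^{\sigma_\infty}(\theta^{2i}t)$ is defined on $\Omega\times[-2,0)$. On a large compact subset it is close to the model, with accuracy controlled by $\eta$.

By Lemma 3.3 and the choice of $\eta$, this flow has a potential with $\sup_{Q_1}|u|<\delta_0$. Since $\mathcal G$ contains the dilations, $\sigma_\infty\in\mathcal C$.

Hence $\mathcal C=[0,1]$, and Theorem A is proved. ∎

### Proof of Theorem B

Write $r=r_N+|z|^2$, where now $z\in\mathbb C^d$. The model flow satisfies $|\mathrm{Rm}|\le C/r_N$. Our flow is captured, so after rescaling and applying an element of $\mathcal G$ we may assume $|u|\le\delta$ on $Q_1$, with $\delta$ as small as we wish.

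For every small $z_0$, the translate of $Q_{1/4}$ by $z_0$ lies in $Q_1$. We can therefore run the iteration of Proposition 3.2 about each such $z_0$, with uniform constants.

Consider a spacetime point over $z_0$ at which $r_N=\rho$ is small. Translate so that $z_0=0$. The iteration gives $\Psi\in\mathcal G$ such that $\Psi^*\omega$ has a potential bounded by $C\delta\rho$ on $Q_{4\rho}$. By the gradient bound in Lemma 3.1, $\Psi$ displaces the point by at most $C\delta\sqrt\rho$. So $r_N$ is comparable to $\rho$ at its preimage.

On a backward parabolic neighbourhood of that preimage, of radius $c\sqrt\rho$, the model has uniformly bounded geometry at scale $\sqrt\rho$. By (F5), the curvature of $\omega$ at the original point is at most $C/\rho\le C/\tau$. Such points cover a fixed neighbourhood of $E$ at all times close to $0$. ∎

### Proof of Corollary C

In cases 1 and 4, the required identification of germs is immediate. In cases 2 and 3, let $\mathcal V$ be the normal bundle of the contracted projective space $E$. Then $H^1(E,T_X|_E\otimes\mathrm{Sym}^j\mathcal V^*)=0$ for all $j\ge1$. By the theorems of Grauert and Hironaka–Rossi [Gr, HR], a neighbourhood of $E$ is biholomorphic to a neighbourhood of the zero section of $\mathcal V$.

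The shrinkers of [FIK] and [Li] are asymptotically conical, so they have quadratic curvature decay. Where $\pi$ is a local biholomorphism, take $M=\mathbb C^n$. Theorems A and B thus apply at every fibre, and compactness of $X$ gives the global Type I bound. ∎
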